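\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Heis}{\mathrm{Heis}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cemb}{\stackrel{c}{\hookrightarrow}}
\newcommand{\wG}{\widehat G}
\newcommand{\wH}{\widehat H}
\newcommand{\wS}{\widehat S}

\begin{document}
\title{Lipschitz-free spaces determine Carnot groups}
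\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lipschitz-free space, Carnot group, complemented subspace, isomorphic classification, tangent group}
\subjclass[2020]{46B03 (primary); 46B20, 53C17, 22E25 (secondary)}

\begin{abstract}
We classify the Lipschitz-free spaces over Carnot groups. Given Carnot groups $G$ and $H$, we show that $\F(H)$ is isomorphic to a complemented subspace of $\F(G)$ if and only if $H$ is a Carnot quotient of a Carnot subgroup of $G$. Consequently, the Banach spaces $\F(G)$ and $\F(H)$ are isomorphic if and only if the groups $G$ and $H$ are. More generally, the free space over a connected Lie group with a compatible left-invariant geodesic metric determines the tangent group, and with it the topological and Hausdorff dimensions. In particular, the free space over the Heisenberg group is not isomorphic to the free space over any subset of a Euclidean space.
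\end{abstract}
\maketitle

\section{Introduction}
The Lipschitz-free space $\F(M)$ turns the Lipschitz geometry of a metric space $M$ into the linear geometry of a Banach space. Ever since the work of Godefroy and Kalton \cite{GK}, a basic problem has been to decide how much of $M$ can be read from the isomorphism class of $\F(M)$. Many results show that a great deal is lost. All separable infinite-dimensional $C(K)$-spaces have the same free space \cite{DF}. The $n$-sphere \cite{AACD} and the real hyperbolic $n$-space \cite{Gar} have the same free space as $\R^n$. Results in the opposite direction are scarce for finite-dimensional geodesic spaces. The main one, due to Naor and Schechtman \cite{NS}, says that $\F(\R^2)$ does not embed into $\F(\R)$.

Groups are a natural testing ground for this problem. Doucha and Kaufmann \cite{DK} established approximation properties of free spaces over compact groups and over certain finitely generated groups. They proposed Carnot groups and connected Lie groups as the next objects of study, and asked whether an $n$-dimensional connected Lie group with a left-invariant Riemannian metric always has the free space of $\R^n$. Earlier, Candido, C\'uth and Doucha \cite[Question 2]{CCD} had asked whether $\F(\cdot)$ and $\Lip_0(\cdot)$ are complete invariants for simply connected nilpotent Lie groups. Free spaces over Carnot groups and their duals were investigated in \cite{AACD,CCD}. However, we know of no published result that distinguishes the free spaces of two Carnot groups of dimension at least two. Even the abelian case is listed as open in \cite{Mas}.

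Our aim is to show that, for Carnot--Carath\'eodory metrics, the free space retains the entire algebraic structure of a Carnot group. We call $H$ a \emph{subquotient} of $G$ if it is the image of a Carnot subgroup of $G$ under a Carnot homomorphism (see Section~\ref{sec:prelim}).

\begin{thmx}\label{thm:A}
Let $G$ and $H$ be Carnot groups with Carnot--Carath\'eodory metrics. Then $\F(H)$ is isomorphic to a complemented subspace of $\F(G)$ if and only if $H$ is a subquotient of $G$. In particular, $\F(G)\simeq\F(H)$ if and only if $G$ and $H$ are isomorphic Carnot groups.
\end{thmx}

For abelian groups this is a statement about dimension only. The substance of the theorem is that the Lie bracket is recovered, so it also separates groups whose layers have equal dimensions. Pansu \cite{Pan} proved that bi-Lipschitz equivalent Carnot groups are isomorphic by differentiating the equivalence. Theorem~\ref{thm:A} reaches his conclusion from a linear isomorphism, which need not come from any map between the groups.

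The difficult implication is local and does not require dilations. A connected Lie group $G$ with a left-invariant Carnot--Carath\'eodory metric will be called a \emph{sub-Riemannian group}. Its metric tangent is a Carnot group, denoted by $\wG$.

\begin{thmx}\label{thm:B}
Let $G$ and $H$ be sub-Riemannian groups, and let $E\subseteq H$ be a measurable set of positive Haar measure. If $\F(E)$ is isomorphic to a complemented subspace of $\F(G)$, then $\wH$ is a subquotient of $\wG$. In particular, $\F(G)\simeq\F(H)$ implies that $\wG$ and $\wH$ are isomorphic.
\end{thmx}

One application (Corollary~\ref{cor:geodesic}) is that, among geodesic metrics, the Riemannian hypothesis in the question of Doucha and Kaufmann is necessary.

To prove Theorem~\ref{thm:B} we represent the embedding and the projection by kernels. Since their composition is the identity, the composed kernel has an atom on the diagonal. The use of atomic parts of kernels goes back to Kalton's work on $L_p$ \cite{Kal78}. Over almost every horizontal line of $H$, the kernel of the embedding is carried by horizontal curves of $G$. Along these curves the atom tells us on which line of $H$ we are. After a blow-up, two lines determine a point, and we obtain a map from a subgroup of $\wG$ to $\wH$ that sends lines into lines. Its derivative is the required homomorphism. The way we pass from one family of curves to another follows an idea from the theory of Alberti representations; see David and Kleiner \cite{DaKl}.

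Section~\ref{sec:prelim} collects background and auxiliary lemmas. Theorem~\ref{thm:B} is proved in Section~\ref{sec:main}. In Section~\ref{sec:carnot} we complete the proof of Theorem~\ref{thm:A} and give examples and applications. Section~\ref{sec:problems} contains some questions.

\section{Preliminaries}\label{sec:prelim}
\subsection{Lipschitz-free spaces}
Banach spaces are real, and $Z_1\cemb Z_2$ means that $Z_1$ is isomorphic to a complemented subspace of $Z_2$. We identify $\Lip_0(M)=\F(M)^*$ with the space of Lipschitz functions modulo constants, and write $\delta(x)$ for the evaluation at $x$. We say that $f_k\to f$ \emph{boundedly pointwise} if $f_k\to f$ pointwise and $\sup_k\|f_k\|_\Lip<\infty$. For separable $M$, a functional on $\Lip_0(M)$ belongs to $\F(M)$ exactly when it is continuous along such sequences. We shall use the following facts.
\begin{enumerate}[(F1)]
\item Each $z\in\F(M)$ can be written as $\sum_j a_j(\delta(q_j)-\delta(p_j))$ with $a_j\geq0$ and $\sum_ja_jd(p_j,q_j)<\infty$. If $z$ annihilates all functions vanishing on a set $N$ containing the base point, then $z\in\F(N)$. See \cite{Wea}.
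\item If $N\subseteq M$ is doubling, then $\F(N)$ is complemented in $\F(M)$. This follows from the work of Lee and Naor \cite{LN}; see \cite[Proposition 1.8]{CCD}.
\item There are a universal constant $C$ and operators $T_k:\F(M)\to\F(B(0,2^k))$, $k\in\mathbb Z$, with $z=\sum_kT_kz$ and $\sum_k\|T_kz\|\leq C\|z\|$ for all $z$ \cite[Lemma 4.2]{Kal04}.
\end{enumerate}
A free ultrafilter $\U$ on $\N$ is fixed throughout.

\subsection{Sub-Riemannian groups and their tangents}
A \emph{sub-Riemannian group} is a nontrivial connected Lie group $G$ together with a Euclidean subspace $W$ that generates its Lie algebra $\mathfrak g$. Elements of $\mathfrak g$ act as left-invariant vector fields, and velocities of curves are identified with elements of $\mathfrak g$. An absolutely continuous curve is \emph{horizontal} if $\gamma'\in W$ almost everywhere. The Carnot--Carath\'eodory distance $d$ is the infimum of the lengths of horizontal curves. It is compatible, left-invariant, proper and geodesic, and bounded sets are doubling. For smooth $f$ we denote by $df:G\to W^*$ the horizontal differential. Then $\|f\|_\Lip=\sup|df|$.

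There are linear maps $M_k:\Lip_0(G)\to C_c^\infty(G)$ such that
\begin{equation}\label{eq:smooth}
\|M_kf\|_\Lip\leq5\|f\|_\Lip\quad\text{and}\quad M_kf\to f-f(1)\text{ pointwise}.
\end{equation}
To obtain them, average the left translates of $f-f(1)$ against a smooth probability density supported in $B(1,1/k)$. Then multiply by a smooth $1/k$-Lipschitz cut-off that equals $1$ on $B(1,k)$ and is supported in $B(1,3k)$.

The group $G$ is a \emph{Carnot group} if it is simply connected and $\mathfrak g=W_1\oplus\dots\oplus W_m$, where $W_1=W$, $[W,W_j]=W_{j+1}$ and $W_{m+1}=0$. The dilations $\Lambda_t$, $t\neq0$, act by $t^j$ on $W_j$ and are automorphisms. A \emph{Carnot homomorphism} is a continuous homomorphism commuting with dilations. A \emph{Carnot subgroup} is a subgroup $K$ generated by $\exp W'$ for a subspace $W'\subseteq W$. It is itself a Carnot group, and by homogeneity its own distance is bi-Lipschitz equivalent to the one inherited from $G$. If $Y_1,\dots,Y_n$ span $W'$, then every $y\in K$ can be written as
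\begin{equation}\label{eq:chow}
y=\exp(s_1Y_{i_1})\cdots\exp(s_lY_{i_l})\quad\text{with}\quad |s_1|+\dots+|s_l|\leq C\,d(1,y),
\end{equation}
where $C$ does not depend on $y$. This is Chow's theorem combined with dilations.

For a general sub-Riemannian group, let $W^j$ be the span of the brackets of at most $j$ elements of $W$. Choose complements $W^j=W^{j-1}\oplus W_j$ and define $\Lambda_t$ on $\mathfrak g$ as before. As $t\to0$, the brackets $\Lambda_t^{-1}[\Lambda_t\,\cdot,\Lambda_t\,\cdot]$ converge to the bracket of a Carnot group $(\wG,\hat d)$, the \emph{tangent group}. We identify it with $\mathfrak g$ by exponential coordinates. Its first layer is $W$, and $\wG=G$ if $G$ is a Carnot group. Put $\Phi_t=\exp\circ\Lambda_t:\wG\to G$. On a given bounded open set, $\Phi_t$ is a diffeomorphism onto its image for small $t>0$. The nilpotent approximation theorem \cite{Mit,Bel} gives the following as $t\to0^+$.
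\begin{enumerate}[(T1)]
\item For $Y\in W$, the pull-back of $tY$ by $\Phi_t$ converges to the left-invariant field $Y$ of $\wG$, locally uniformly with all derivatives.
\item $t^{-1}d(\Phi_t(y),\Phi_t(y'))\to\hat d(y,y')$ locally uniformly. For each $R>0$ and all small $t$, we have $B_G(1,Rt)\subseteq\Phi_t(B_{\wG}(1,R+1))$.
\end{enumerate}

\begin{lemma}\label{lem:stable}
Given $Y\in W$ and $L,\alpha>0$, there is $\eta>0$ with the following property. If $0<s\leq\eta$ and $\gamma:[0,s]\to G$ is horizontal, with $|\gamma'|\leq L$ and $\int_0^s|\gamma'-Y|\leq\eta s$, then $d(\gamma(t),\gamma(0)\exp(tY))\leq\alpha s$ for all $t\in[0,s]$.
\end{lemma}
\begin{proof}
Otherwise take counterexamples with $\eta\to0$ and $\gamma(0)=1$. The curves $t\mapsto\Phi_s^{-1}(\gamma(st))$ and $t\mapsto\Phi_s^{-1}(\exp(stY))$, $t\in[0,1]$, stay in a bounded set by (T2). By (T1) and Gr\"onwall's inequality, both converge uniformly to the curve $\exp(tY)$ of $\wG$. This contradicts (T2).
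\end{proof}

\subsection{Three tools}
The first tool is the standard representation of an operator into $L_\infty$ by a kernel.

\begin{lemma}\label{lem:kernel}
Let $(\Omega,m)$ be a finite measure space and $V$ a finite-dimensional Euclidean space. Let $(X,f)\mapsto L_Xf$ be a bilinear map $V\times C_c^\infty(G)\to L_\infty(m)$ with $\|L_Xf\|_\infty\leq C|X|\,\|f\|_\Lip$. Then there is a measurable family $(\kappa_\omega)_{\omega\in\Omega}$ of $\mathrm{Hom}(V,W)$-valued measures on $G$, with uniformly bounded variations, such that for all $X$ and $f$,
\[
L_Xf(\omega)=\int_G\langle df,d\kappa_\omega X\rangle\quad\text{for almost every }\omega.
\]
\end{lemma}
\begin{proof}
For $X$ in a basis of $V$, the injectivity of $L_\infty(m)$ allows us to extend $df\mapsto L_Xf$ to an operator on $C_0(G;W^*)$. Choose representatives of the images of a countable dense $\mathbb Q$-linear subspace. For almost every $\omega$, evaluation at $\omega$ is then a bounded functional, to which the Riesz theorem applies.
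\end{proof}

The second tool extracts curves from an element of the free space. We use the superposition principle \cite[Theorem 8.2.1]{AGS}, which goes back to Smirnov \cite{Smi}, in the following form. \emph{If $m$ is a probability measure on $\R^N$ and $v$ is a bounded Borel field with $\operatorname{div}(vm)=0$, then there is a random integral curve $\gamma:[0,1]\to\R^N$ of $v$ such that $\gamma(t)$ has law $m$ for every $t$.} The lemma below is close to known results on metric $1$-currents. For its conclusion, and for the idea of closing up a current before decomposing it, compare \cite{Sch,MM}.

\begin{lemma}\label{lem:curve}
Let $\mu$ be a finite positive measure on $G$ with compact support, and let $a:G\to W$ be a Borel map with $|a|\leq L$, where $L\geq1$. Suppose that some $z\in\F(G)$ satisfies
\[
\langle f,z\rangle=\int\langle df,a\rangle\,d\mu\qquad(f\in C_c^\infty(G)).
\]
Then for every Borel set $F$ with $\mu(F)>0$ there is a horizontal curve $\gamma:[0,1]\to G$ with $|\gamma'|\leq L$ such that the set $\{t:\gamma(t)\in F,\ \gamma'(t)=a(\gamma(t))\}$ has positive measure.
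\end{lemma}
\begin{proof}
Take $\theta\in C_c^\infty(G)$ equal to $1$ near $\supp\mu$. Then $\langle f,z\rangle=\langle\theta f,z\rangle$ for $f\in C_c^\infty(G)$, and by \eqref{eq:smooth} also for every Lipschitz $f$ with $f(1)=0$. So by (F1) we can write $z=\sum_ja_j(\delta(q_j)-\delta(p_j))$, with all the points in one ball and $\sum_ja_jd_j<\infty$, where $d_j=d(p_j,q_j)$.

In $G\times\R$ consider the unit speed path that rises from $(q_j,0)$ to $(q_j,d_j)$, follows a geodesic to $(p_j,d_j)$, and descends to $(p_j,0)$. Let $m'$ be the sum of the length measures of these paths, with weights $a_j$. The corresponding sum of their tangent vector measures is $a'm'$, where $a'$ takes values in the unit ball of $W\oplus\R$. The measure $m'$ is finite, has compact support, and gives no mass to $G\times\{0\}$.

Place $\mu$ on $G\times\{0\}$ and put $m=\mu+m'$. Let $v=a$ on $G\times\{0\}$ and $v=a'$ elsewhere. For every smooth $f$ on $G\times\R$ with compact support,
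\[
\int vf\,dm=\langle f(\cdot,0),z\rangle+\sum_ja_j\big(f(p_j,0)-f(q_j,0)\big)=0.
\]
Embed $G\times\R$ properly in some $\R^N$, normalize $m$, and apply the superposition principle. Almost every curve stays in $\supp m$, and the expected time spent in $F\times\{0\}$ is positive. Choose a curve that spends positive time there and project it to $G$.
\end{proof}

The third tool is a regularity statement. Distributions that are polynomial along horizontal lines were studied in general by Antonelli and Le Donne \cite{ALD}. We derive what we need from the theorem of Helffer and Nourrigat \cite{HN}: \emph{a homogeneous left-invariant differential operator on a Carnot group is hypoelliptic if it acts injectively on the smooth vectors of every nontrivial irreducible unitary representation.}

\begin{lemma}\label{lem:scalar}
Let $n\geq2$, and let $Y_1,\dots,Y_n$ span the first layer of a Carnot group $K$. Let $e_1,\dots,e_n$ be the standard basis of $\R^n$, and put $Y_0=\sum_iY_i$ and $e_0=\sum_ie_i$. Suppose that $g:K\to\R^n$ is continuous and
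\[
g(y\exp(sY_j))-g(y)\in\R e_j\qquad(y\in K,\ s\in\R,\ 0\leq j\leq n).
\]
Then there is a smooth function $\lambda$ on $K$ such that this difference always equals $\big(\int_0^s\lambda(y\exp(tY_j))\,dt\big)e_j$. If $g$ is Lipschitz, then $\lambda$ is constant.
\end{lemma}
\begin{proof}
Let $i,j\in\{1,\dots,n\}$ be distinct. In the sense of distributions, $Y_jg_i=0$ and $Y_0(g_i-g_j)=0$. Hence $\lambda:=Y_ig_i$ does not depend on $i$. Since $Y_jg_i=0$, we have $Y_jZg_i=[Y_j,Z]g_i$ for every left-invariant field $Z$. If $m$ is the step of $K$, it follows that
\[
Y_j^m\lambda=\big((\operatorname{ad}Y_j)^mY_i\big)g_i=0\qquad(1\leq j\leq n).
\]
So $\lambda$ is annihilated by $\mathcal L=\sum_{j=1}^nY_j^{2m}$.

Suppose that $\mathcal L$ annihilates a smooth vector $v$ of a unitary representation. By skew-symmetry $Y_j^mv=0$ for each $j\geq 1$. The orbit of $v$ under $\exp(tY_j)$ is then a bounded polynomial in $t$, hence constant, and so $v$ is fixed by $K$. Therefore $\mathcal L$ is hypoelliptic and $\lambda$ is smooth. The integral formula follows from $Y_jg=\lambda e_j$ and the continuity of $g$.

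If $g$ is Lipschitz, then $t\mapsto\lambda(y\exp(tY_j))$ is a bounded polynomial for every $y$ and every $j\geq1$. By \eqref{eq:chow}, $\lambda$ is constant.
\end{proof}

\section{Lipschitz-free spaces over sub-Riemannian groups}\label{sec:main}
We shall prove the following operator version of Theorem~\ref{thm:B}.

\begin{theorem}\label{thm:op}
Let $G$ and $H$ be sub-Riemannian groups, and let
\[
P:\Lip_0(G)\to\Lip_0(H),\qquad S:\Lip_0(H)\to\Lip_0(G)
\]
be $w^*$-continuous operators. Suppose that there is a measurable set $E\subseteq H$ of positive measure such that $PSu-u$ is constant on $E$ for every $u$. Then $\wH$ is a subquotient of $\wG$.
\end{theorem}

Let $V$ and $W$ be the horizontal subspaces of $H$ and $G$. If $\dim V=1$, then $\wH=\R$ and there is nothing to prove. So let $X_1,\dots,X_n$ be an orthonormal basis of $V$, with $n\geq2$, and put
\[
X_0=X_1+\dots+X_n,\qquad\X=\{X_0,X_1,\dots,X_n\},\qquad L=\sqrt n.
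\]
After a left translation, we may assume that $E$ meets every neighbourhood of $1$ in a set of positive measure.

Distinct elements of $\X$ are linearly independent, and $d$ dominates a Riemannian distance. So there are $\tau,C_0>0$ such that
\begin{equation}\label{eq:trans}
|t|+|t'|\leq C_0\,d(\exp(tX),\exp(t'X'))\qquad(X\neq X'\in\X,\ |t|,|t'|\leq\tau).
\end{equation}
Write $\ell_X(x)=\{x\exp(tX):|t|\leq\tau\}$. Decreasing $\tau$ if necessary, choose for each $X\in\X$ a hypersurface $\Sigma_X\ni1$ such that $(p,t)\mapsto p\exp(tX)$ is a diffeomorphism of $\Sigma_X\times(-\tau/2,\tau/2)$ onto a bounded open set $O_X$. The images of the sets $\{p\}\times(-\tau/2,\tau/2)$ are called \emph{$X$-leaves}. Put $O=\bigcup_XO_X$ and $O'=\bigcap_XO_X$.

\subsection{From operators to curves}
All the measure theory is confined to this subsection. Its outcome is expressed through the following notion. It is helpful to think of a pair $(x,y)\in H\times G$ as a point $y$ of $G$ carrying the label $x$.

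\begin{definition}
Fix linear maps $A:V\to W$ and $b:V\to V$, an open set $U\subseteq H$, and $\alpha>0$. Let $Z\subseteq H\times G$ be compact, $X\in\X$ and $s\neq0$. Given $(x,y)\in H\times G$, let $Z'$ consist of those $(x',y')\in Z$ for which $x'\in\ell_X(x)$ and $y'$ is at distance at most $\alpha|s|$ from the arc $\{y\exp(tsAX):0\leq t\leq1\}$. We say that $(x,y)$ has an \emph{$(X,s)$-move in $Z$} if:
\begin{enumerate}[\upshape(M1)]
\item some $(x',y')\in Z'$ satisfies $d(y',y\exp(sAX))\leq\alpha|s|$;
\item there is a probability measure $\nu$ on $Z'$ such that, for all $u\in C_c^\infty(U)$,
\[
\Big|Su(y\exp(sAX))-Su(y)-s\int(bX)u(x')\,d\nu(x',y')\Big|\leq\alpha|s|\,\|u\|_\Lip.
\]
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:moves}
There are linear maps $A:V\to W$ and $b:V\to V$, with $b\neq0$, for which the following holds. For every $\alpha\in(0,1]$ and $k\in\N$ there are numbers $\sigma,s_0\in(0,\alpha]$, an open ball $U=B(p,\sigma)\subseteq H$, and nonempty compact sets
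\[
Z_k\subseteq\dots\subseteq Z_1\subseteq Z_0\subseteq B(p,\alpha\sigma)\times G
\]
such that every point of $Z_j$, $1\leq j\leq k$, has an $(X,s)$-move in $Z_{j-1}$ whenever $X\in\X$ and $0<|s|\leq s_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the kernel of $P$.} Apply Lemma~\ref{lem:kernel} to $(X,f)\mapsto X(Pf)|_O$, with a Haar measure $dx$ on $O$. Let $\pi_x$ be the variation of the resulting measure $\kappa_x$, regarded as a measure on $\{x\}\times G$. Then $\pi=\int_O\pi_x\,dx$ is a finite measure on $O\times G$. Let $\mathbf A$ be the density of $\int_O\kappa_x\,dx$ with respect to $\pi$. It is a Borel map with values in the unit ball of $\mathrm{Hom}(V,W)$. For $\omega=(x,y)$ and $f\in C_c^\infty(G)$, put $D_Xf(\omega)=\langle df(y),\mathbf A(\omega)X\rangle$. Then
\begin{equation}\label{eq:P}
\int D_Xf\,d\pi_x=X(Pf)(x)\quad\text{for almost every }x\in O.
\end{equation}

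For an arbitrary Lipschitz function $f$, define $D_Xf$ as the $w^*$-limit of $D_XM_kf$ in $L_\infty(\pi)$ along $\U$. This extension is bounded and bilinear in $(X,f)$. Since $P$ is $w^*$-continuous, $X(PM_kf)\to X(Pf)$ in the $w^*$-topology of $L_\infty(O)$, so \eqref{eq:P} remains valid. Mazur's theorem in $L_2(\pi)$ shows that, for every $f$ and $X$,
\begin{equation}\label{eq:mazur}
\begin{gathered}
\text{there are }f_l\in C_c^\infty(G)\text{ with }f_l\to f-f(1)\text{ boundedly pointwise}\\
\text{and }D_Xf_l\to D_Xf\quad\pi\text{-almost everywhere.}
\end{gathered}
\end{equation}

\emph{Step 2: the atom.} Apply Lemma~\ref{lem:kernel} again, now on the group $H$, to the map $(X,u)\mapsto D_XSu\in L_\infty(\pi)$. We obtain $\mathrm{Hom}(V,V)$-valued measures $\beta_\omega$ on $H$ with
\[
D_XSu(\omega)=\int\langle du,d\beta_\omega X\rangle.
\]
For $\omega=(x,y)$ put $\mathbf b(\omega)=\beta_\omega(\{x\})$. We have $X(PSu)=Xu$ almost everywhere on $E$. By \eqref{eq:P} and separability, almost every $x\in E\cap O$ satisfies
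\[
\iint\langle du,d\beta_\omega X\rangle\,d\pi_x(\omega)=Xu(x)\quad\text{for all }X\in V,\ u\in C_c^\infty(H).
\]
Test this on functions whose supports shrink to $x$, whose differentials are uniformly bounded, and whose differential at $x$ is a fixed element of $V^*$. Dominated convergence gives $\int\mathbf b\,d\pi_x=\mathrm{Id}_V$. Thus $\mathbf b\neq0$ on a subset of $O'\times G$ of positive measure. We fix a pair $(A,b)$, with $b\neq0$, in the essential range of $(\mathbf A,\mathbf b)$ on $O'\times G$.

\emph{Step 3: restriction to one leaf.} Fix $X\in\X$. For an $X$-leaf $\ell$, let $\pi_\ell$ be the integral of the measures $\pi_x$, $x\in\ell$, with respect to the flow parameter. By Fubini's theorem, a Borel subset of $O_X\times G$ is $\pi$-null if and only if it is $\pi_\ell$-null for almost every $\ell$. We assert that for almost every $\ell$ and every $\theta\in L_1(\pi_\ell)$,
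\begin{equation}\label{eq:flat}
f\mapsto\int\theta\,D_Xf\,d\pi_\ell\quad(f\in C_c^\infty(G))\quad\text{is represented by an element of }\F(G).
\end{equation}
By \eqref{eq:smooth}, the functions $\theta$ with this property form a closed subspace of $L_1(\pi_\ell)$. By \eqref{eq:P}, Fubini's theorem and separability, almost every $\ell$ satisfies
\[
\int_{[q,q']\times G}D_Xf\,d\pi_\ell=Pf(q')-Pf(q)
\]
for all subarcs $[q,q']$ of $\ell$ and all $f\in C_c^\infty(G)$. So the indicators of the sets $[q,q']\times G$ have property \eqref{eq:flat}. Next, if $\theta$ corresponds to $z\in\F(G)$ and $g\in C_c^\infty(G)$, then
\[
\int\theta\,g(y)\,D_Xf\,d\pi_\ell=\langle gf,z\rangle-\int\theta\,f(y)\,D_Xg\,d\pi_\ell .
\]
The right-hand side is defined for all Lipschitz $f$, vanishes on constants, and is continuous under bounded pointwise convergence. Hence $\theta g$ has property \eqref{eq:flat} as well. The products $\mathbf 1_{[q,q']}(x)g(y)$ span a dense subspace of $L_1(\pi_\ell)$, which proves the assertion.

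\emph{Step 4: the set $Z_0$.} Let $\alpha$ be given, and put $\alpha'=\alpha/(2+2\|S\|)$. Choose $\eta>0$ so small that $8L\eta\leq\alpha$, and that Lemma~\ref{lem:stable} holds for all $Y=\pm AX$, $X\in\X$, with $\alpha'$ and $2L\eta$ in place of $\alpha$ and $\eta$. For small $\sigma\in(0,\alpha]$, the set of $\omega=(x,y)\in O'\times G$ satisfying
\[
\|\mathbf A(\omega)-A\|\leq\eta,\qquad\|\mathbf b(\omega)-b\|\leq\eta,\qquad|\beta_\omega|\big(B(x,2\sigma)\setminus\{x\}\big)\leq\eta
\]
has positive measure. Choose a compact subset $Z_0$ of it that has positive measure and lies in some $B(p,\alpha\sigma)\times G$. Put $U=B(p,\sigma)$. For $u\in C_c^\infty(U)$ and $X\in\X$ we then have
\begin{equation}\label{eq:local}
|D_XSu(x,y)-(bX)u(x)|\leq2L\eta\|u\|_\Lip\quad\text{for $\pi$-almost every }(x,y)\in Z_0.
\end{equation}

\emph{Step 5: finding moves.} Let $X\in\X$, and let $Z\subseteq Z_0$ be compact with $\pi(Z)>0$. We show that some point of $Z$ has an $(X,s)$-move in $Z$ for all sufficiently small $s\neq0$.

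Fix a countable set $\mathcal D\subseteq C_c^\infty(U)$ that is dense for the Lipschitz norm. For each $u\in\mathcal D$, fix a sequence $(f_l)$ as in \eqref{eq:mazur} for $f=Su$. Choose an $X$-leaf $\ell$ such that $\pi_\ell(Z)>0$, property \eqref{eq:flat} holds, and \eqref{eq:mazur} and \eqref{eq:local} hold $\pi_\ell$-almost everywhere for all $u\in\mathcal D$. Disintegrate over $G$:
\[
\pi_\ell|_Z=\int_G\nu_y\,d\mu(y),\qquad a(y):=\int\mathbf A(\omega)X\,d\nu_y(\omega).
\]
There is a Borel set $F$ of full $\mu$-measure such that, for $y\in F$, the measure $\nu_y$ is a probability measure on $Z\cap(\ell\times\{y\})$, and \eqref{eq:mazur} and \eqref{eq:local} hold $\nu_y$-almost everywhere for all $u\in\mathcal D$. On $F$ we have $|a|\leq L$ and $|a-AX|\leq L\eta$.

By \eqref{eq:flat} with $\theta=\mathbf 1_Z$, Lemma~\ref{lem:curve} applies. It gives a horizontal curve $\gamma$ with $|\gamma'|\leq L$ and a set $J\subseteq(0,1)$ of positive measure on which $\gamma\in F$ and $\gamma'=a(\gamma)$. Let $u\in\mathcal D$. On $J$ we have $(f_l\circ\gamma)'(t)=\int D_Xf_l\,d\nu_{\gamma(t)}$, and these functions converge pointwise, with a uniform bound, to $\int D_XSu\,d\nu_{\gamma(t)}$. On the other hand, $(f_l\circ\gamma)'\to(Su\circ\gamma)'$ in the $w^*$-topology of $L_\infty[0,1]$. Together with \eqref{eq:local}, this yields
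\begin{equation}\label{eq:along}
\Big|(Su\circ\gamma)'(t)-\int(bX)u\,d\nu_{\gamma(t)}\Big|\leq2L\eta\|u\|_\Lip\quad\text{for almost every }t\in J.
\end{equation}

Let $t_0\in J$ be a density point of $J$. Put $y=\gamma(t_0)$ and choose $x\in\ell$ with $(x,y)\in Z$. Note that $\ell\subseteq\ell_X(x)$. Let $I$ be the interval between $t_0$ and $t_0+s$, so that $|I\setminus J|=o(|s|)$. For small $|s|$ we have $\int_I|\gamma'-AX|\leq2L\eta|s|$, and Lemma~\ref{lem:stable} gives
\begin{equation}\label{eq:straight}
d\big(\gamma(t),y\exp((t-t_0)AX)\big)\leq\alpha'|s|\qquad(t\in I).
\end{equation}
Taking $t\in I\cap J$ at distance $o(|s|)$ from $t_0+s$, we obtain (M1). For (M2), let $\nu$ be the average of $\nu_{\gamma(t)}$ over $t\in I\cap J$. By \eqref{eq:along} and \eqref{eq:straight}, for $u\in\mathcal D$ the left-hand side of (M2) is at most
\[
\big(\|S\|\alpha'|s|+2L\eta|s|+L(\|S\|+\|b\|)\,|I\setminus J|\big)\|u\|_\Lip.
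\]
The coefficient does not depend on $u$, and it is at most $\alpha|s|$ for small $|s|$. By density, (M2) holds for all $u\in C_c^\infty(U)$.

\emph{Step 6: iteration.} Let $Z\subseteq Z_0$ be compact with $\pi(Z)>0$. For $s_0>0$, let $Z(X,s_0)$ be the set of points of $Z$ that have an $(X,s)$-move in $Z$ whenever $0<|s|\leq s_0$. This set is closed, because $Z$ and the set of probability measures on $Z$ are compact. The set $Z\setminus\bigcup_lZ(X,1/l)$ is $\pi$-null, since otherwise Step 5 could be applied to a compact subset of it. Hence $\bigcap_{X\in\X}Z(X,s_0)$ has positive measure for small $s_0$. Starting from $Z_0$, apply this construction $k$ times and keep the smallest $s_0$.
\end{proof}

\begin{lemma}\label{lem:b}
The map $b$ is a nonzero multiple of the identity.
\end{lemma}
\begin{proof}
Let $X\in\X$, and let $\xi\in V^*$ be a unit functional with $\xi(X)=0$. Choose a smooth function $h$ on $O_X$ that is constant on $X$-leaves, with $h(1)=0$ and $dh(1)=\xi$. Apply Proposition~\ref{prop:moves} with $k=1$ and small $\alpha$, and pick $(x,y)\in Z_1$. Take $\chi\in C_c^\infty(U)$, with $0\leq\chi\leq1$, equal to $1$ near the projection of $Z_0$ to $H$. Put
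\[
u_l(x')=l^{-1}\chi(x')\sin\big(l\,h(x^{-1}x')\big).
\]
Then $u_l\to0$ uniformly and $\|u_l\|_\Lip\leq2$ for large $l$. Hence $Su_l\to0$ in the $w^*$-topology.

If $(x',y')\in Z_0$ and $x'\in\ell_X(x)$, then $x^{-1}x'$ lies on the $X$-leaf through $1$ by \eqref{eq:trans}. So $h(x^{-1}x')=0$, and $(bX)u_l(x')=\langle dh(x^{-1}x'),bX\rangle$. This value does not depend on $l$, and it tends to $\xi(bX)$ uniformly as $\alpha\to0$. In (M2), fix $s=s_0$ and let $l\to\infty$; then let $\alpha\to0$. We get $\xi(bX)=0$.

Thus $X_1,\dots,X_n$ and their sum are eigenvectors of $b$, and $b$ is scalar.
\end{proof}

From now on the operator $P$ plays no role. Dividing $S$ by a nonzero constant, we may therefore assume that Proposition~\ref{prop:moves} holds with $b=\mathrm{Id}_V$.

\subsection{Passing to the tangent groups}
\begin{proof}[Proof of Theorem~\ref{thm:op}]
Put $Y_j=AX_j$ for $0\leq j\leq n$, and let $K$ be the subgroup of $\wG$ generated by $\exp(AV)$. Let $\xi_1,\dots,\xi_n:\wH\to\R$ be the first-layer coordinates dual to $X_1,\dots,X_n$. They are homomorphisms. Fix $\psi\in C_c^\infty(\wH)$ that agrees with $\xi_1$ on $B_{\wH}(1,3)$.

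\medskip
\emph{Choice of scales.} For each $k$, apply Proposition~\ref{prop:moves} with $\alpha=1/k$. Denote the resulting objects by $\sigma_k$, $s_k$, $U_k$ and $Z^k_j$. Pick $(\bar x_k,\bar y_k)\in Z^k_k$ and put $r_k=s_k/k$. This will be the scale in $G$.

For $u\in C_c^\infty(\wH)$, large $k$ and $0<\varepsilon\leq2\sigma_k/k$, define a function $u^{k,\varepsilon}$ supported near $\bar x_k$ by
\[
u^{k,\varepsilon}(\bar x_k\Phi_\varepsilon(x))=\varepsilon u(x).
\]
By (T2), it belongs to $C_c^\infty(U_k)$ for large $k$. By (T1), its horizontal differential at $\bar x_k\Phi_\varepsilon(x)$ tends to $du(x)$ as $k\to\infty$, uniformly in $x$ and $\varepsilon$. In particular $\|u^{k,\varepsilon}\|_\Lip\to\|u\|_\Lip$. Consider
\[
\Delta_k(\varepsilon)=r_k^{-1}\big(S\psi^{k,\varepsilon}(\bar y_k\exp(r_kY_1))-S\psi^{k,\varepsilon}(\bar y_k)\big).
\]
Since $S$ is $w^*$-continuous, $\Delta_k$ is continuous and tends to $0$ as $\varepsilon\to0$. All labels of points of $Z_0^k$ lie within $2\sigma_k/k$ of $\bar x_k$, so (M2) gives $\Delta_k(2\sigma_k/k)\to1$. Hence for large $k$ we can choose $\varepsilon_k\in(0,2\sigma_k/k]$ with $\Delta_k(\varepsilon_k)=1/2$. This will be the scale in $H$.

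\medskip
\emph{The limit operator.} All limits and asymptotic estimates in $k$ are now taken along $\U$. A sequence $(x_k)$ in $H$ \emph{tends to} $x\in\wH$ if $d(x_k,\bar x_k\Phi_{\varepsilon_k}(x))=o(\varepsilon_k)$. By (T2), every sequence with $d(x_k,\bar x_k)=O(\varepsilon_k)$ tends to a unique point. By (T1), if $(x_k)$ tends to $x$ and $t_k\to t$, then $(x_k\exp(\varepsilon_kt_kX))$ tends to $x\exp(tX)$. We use the same terminology in $G$, with $\bar y_k$ and $r_k$.

For $u\in C_c^\infty(\wH)$ and $y\in\wG$, put
\[
\wS u(y)=\lim_kr_k^{-1}\big(Su^{k,\varepsilon_k}(y_k)-Su^{k,\varepsilon_k}(\bar y_k)\big),
\]
where $(y_k)$ is any sequence tending to $y$. Then $\wS$ is well defined and linear, $\|\wS u\|_\Lip\leq\|S\|\,\|u\|_\Lip$, $\wS u(1)=0$, and
\begin{equation}\label{eq:half}
\wS\psi(\exp Y_1)=1/2.
\end{equation}
In particular $Y_1\neq0$, so $K$ is a nontrivial Carnot subgroup of $\wG$.

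Call a sequence $(x_k,y_k)$ \emph{admissible over} $y\in K$ if $(y_k)$ tends to $y$ and $(x_k,y_k)\in Z^k_{j_k}$ with $j_k\to\infty$. The sequence $(\bar x_k,\bar y_k)$ is admissible over $1$. If $(x_k,y_k)$ is admissible over $y$, then (M1), applied to the $(X,r_ks)$-moves, gives a sequence $(x'_k,y'_k)$ that is admissible over $y\exp(sAX)$ and satisfies $x_k'\in\ell_X(x_k)$. By \eqref{eq:chow}, there are admissible sequences over every point of $K$. Note that no convergence of the labels $x_k$ is known yet.

Let $(x_k,y_k)$ be admissible over $y$, let $X\in\X$ and $s\neq0$, and let $\nu_k$ be the measure given by (M2) for the $(X,r_ks)$-move. Transfer its first marginal to $\wH$ by the chart $\bar x_k\Phi_{\varepsilon_k}$, and take the limit against compactly supported continuous functions. We obtain a positive measure $\nu=\nu_{y,X,s}$ on $\wH$, of mass at most $1$, with
\begin{equation}\label{eq:incr}
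\wS u(y\exp(sAX))-\wS u(y)=s\int Xu\,d\nu\qquad(u\in C_c^\infty(\wH)).
\end{equation}
A finite signed measure that annihilates all functions $Xu$ is invariant under the flow of $X$. It is therefore zero, because this flow translates one of the coordinates $\xi_i$. So \eqref{eq:incr} determines $\nu$, which consequently does not depend on the admissible sequence. By construction, for every admissible sequence over $y$,
\begin{equation}\label{eq:supp}
\text{each point of }\supp\nu_{y,X,s}\text{ is the limit of a sequence }p_k\in\ell_X(x_k).
\end{equation}

\medskip
\noindent{\bf Claim 1.} All the measures $\nu_{y,X,s}$ are nonzero.

\smallskip
Take $\chi\in C_c^\infty(\wH)$ equal to $1$ near the identity, and put $u_{i,R}=\xi_i\cdot(\chi\circ\Lambda_{1/R})$. By homogeneity, the Lipschitz constant of $u_{i,R}$ does not depend on $R$. Moreover, $du_{i,R}\to d\xi_i$ pointwise as $R\to\infty$. By \eqref{eq:incr}, \eqref{eq:chow} and dominated convergence, $(\wS u_{i,R})_{i=1}^n$ converges pointwise on $K$ to a Lipschitz map $g:K\to\R^n$ with
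\[
g(y\exp(sY_j))-g(y)=s\,\|\nu_{y,X_j,s}\|\,e_j\qquad(0\leq j\leq n).
\]
By Lemma~\ref{lem:scalar}, all these masses equal the same constant. It is nonzero by \eqref{eq:half}.

\medskip
\noindent{\bf Claim 2.} There is a map $\varphi:K\to\wH$ such that the labels of every admissible sequence over $y$ tend to $\varphi(y)$. Moreover, for $X\in\X$ and $s\neq0$,
\begin{equation}\label{eq:lines}
\supp\nu_{y,X,s}\subseteq\varphi(y)\exp(\R X),\qquad\varphi(y\exp(sAX))\in\varphi(y)\exp(\R X).
\end{equation}

\smallskip
Using Claim 1, fix $p\in\supp\nu_{y,X_1,1}$ and $p'\in\supp\nu_{y,X_2,1}$. Let $(x_k,y_k)$ be any admissible sequence over $y$. By \eqref{eq:supp}, there are $t_k,t_k'\in[-\tau,\tau]$ such that $(x_k\exp(t_kX_1))$ tends to $p$ and $(x_k\exp(t_k'X_2))$ tends to $p'$. By \eqref{eq:trans}, $|t_k|+|t'_k|=O(\varepsilon_k)$. So $(x_k)$ tends to a common point of $p\exp(\R X_1)$ and $p'\exp(\R X_2)$. These two lines have at most one common point, as the coordinate $\xi_1$ shows. This defines $\varphi(y)$.

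Now let $p_k=x_k\exp(t_kX)\in\ell_X(x_k)$ be any sequence that has a limit. By \eqref{eq:trans} with $t'=0$, we have $t_k=O(\varepsilon_k)$, so the limit lies in $\varphi(y)\exp(\R X)$. Applying this to the sequences in \eqref{eq:supp}, and to the labels $x_k'$ given by (M1), we obtain \eqref{eq:lines}.

\medskip
\noindent{\bf Claim 3.} The map $\varphi$ is not constant.

\smallskip
Clearly $\varphi(1)=1$. Suppose that $\varphi\equiv1$. Let $\nu_k$ be the measure of the $(X_1,r_k)$-move of $(\bar x_k,\bar y_k)$, and choose $(x_k,y_k)\in\supp\nu_k$ with $d(x_k,\bar x_k)$ maximal. This point belongs to $Z^k_{k-1}$, and $y_k$ is within $r_k/k$ of the arc $\bar y_k\exp([0,r_k]Y_1)$. So the sequence is admissible over a point of $\exp([0,1]Y_1)$. By Claim 2, $d(x_k,\bar x_k)=o(\varepsilon_k)$. Hence $\nu_{1,X_1,1}$ is the unit mass at $1$, and \eqref{eq:incr} gives $\wS\psi(\exp Y_1)=X_1\psi(1)=1$. This contradicts \eqref{eq:half}.

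\medskip
\noindent{\bf Claim 4.} There is a smooth function $\lambda\not\equiv0$ on $K$ such that
\begin{equation}\label{eq:ode}
\varphi(y\exp(sY_i))=\varphi(y)\exp\Big(\Big(\int_0^s\lambda(y\exp(tY_i))\,dt\Big)X_i\Big)\qquad(1\leq i\leq n).
\end{equation}

\smallskip
We first check that $\xi_i\circ\varphi$ is continuous. Choose $j\in\{1,\dots,n\}\setminus\{i\}$. For $u\in C_c^\infty(\wH)$, the function $I_u(y)=\wS u(y\exp Y_j)-\wS u(y)$ is continuous on $K$. We have $X_j\xi_i=0$, and by \eqref{eq:lines} the function $\xi_i$ equals $\xi_i(\varphi(y))$ on $\supp\nu_{y,X_j,1}$. So \eqref{eq:incr} gives
\[
I_{\xi_iu}(y)=\xi_i(\varphi(y))\,I_u(y).
\]
Since $\nu_{y,X_j,1}\neq0$, the remark after \eqref{eq:incr} shows that for each $y$ there is $u$ with $I_u(y)\neq0$. Thus $\xi_i\circ\varphi$ is locally a quotient of continuous functions.

By \eqref{eq:lines}, Lemma~\ref{lem:scalar} applies to $(\xi_i\circ\varphi)_{i=1}^n$ and provides $\lambda$. A point of $\varphi(y)\exp(\R X_i)$ is determined by its coordinate $\xi_i$, so \eqref{eq:ode} follows. By Claim 3 and \eqref{eq:chow}, $\lambda\not\equiv0$.

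\medskip
It remains to differentiate $\varphi$. Fix $y_0\in K$ with $c=\lambda(y_0)\neq0$. Suppose that
\[
\exp(s_1Y_{i_1})\cdots\exp(s_lY_{i_l})=1\quad\text{in }K,
\]
where $1\leq i_1,\dots,i_l\leq n$. The same relation holds with $ts_1,\dots,ts_l$ for every $t>0$. Following this closed path from $y_0$ and using \eqref{eq:ode}, we get
\[
\exp\big(ts_1(c+o(1))X_{i_1}\big)\cdots\exp\big(ts_l(c+o(1))X_{i_l}\big)=1\quad\text{in }\wH
\]
as $t\to0$. Apply the automorphism $\Lambda_{1/(ct)}$ and let $t\to0$. The result is
\[
\exp(s_1X_{i_1})\cdots\exp(s_lX_{i_l})=1.
\]
Therefore $\exp(sY_i)\mapsto\exp(sX_i)$ extends to a well-defined homomorphism $K\to\wH$. It is onto, it commutes with dilations, and it is Lipschitz by \eqref{eq:chow}. So $\wH$ is a subquotient of $\wG$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By (F2), we may replace $E$ by a compact subset of positive measure. Again by (F2), there is a projection $Q:\F(H)\to\F(E)$. Let $T:\F(E)\to\F(G)$ and $R:\F(G)\to\F(E)\subseteq\F(H)$ satisfy $RT=\mathrm{Id}$. Then Theorem~\ref{thm:op} applies to $P=(TQ)^*$ and $S=R^*$.

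If $\F(G)\simeq\F(H)$, then each of $\wG$ and $\wH$ is a subquotient of the other, so their dimensions agree. A subquotient of full dimension is isomorphic to the whole group.
\end{proof}

\section{Lipschitz-free spaces over Carnot groups}\label{sec:carnot}
We now show that subquotients do give complemented subspaces. For a compact normal subgroup, a projection onto the free space of the quotient was obtained in \cite{DK} by averaging over cosets. Our kernels are not compact, so we average against a weight and work with one ball at a time. We use the fact that $\F(K)\simeq\ell_1(\F(K))$ for every Carnot group $K$; see \cite{AACD} and \cite[Section 3.1]{AM}.

\begin{proposition}\label{prop:quot}
If $q:K\to H$ is a surjective Carnot homomorphism, then $\F(H)\cemb\F(K)$.
\end{proposition}
\begin{proof}
Let $N=\ker q$, with a bi-invariant Haar measure $dn$, and let $B$ be the closed unit ball of $H$. Choose $\theta\in C_c^\infty(K)$ such that $\int_N\theta(ny)\,dn=1$ whenever $q(y)\in B$. For a Lipschitz function $f$ on $K$ with $f(1)=0$, put
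\[
Qf(q(y))=\int_Nf(ny)\theta(ny)\,dn.
\]
Horizontal curves lift through $q$. Hence any $x,x'\in H$ have preimages $y,y'$ with $d(y,y')\leq Cd(x,x')$. The measure of $\{n:ny\in\supp\theta\}$ is bounded by that of $N\cap(\supp\theta)(\supp\theta)^{-1}$. Since $d(ny,ny')=d(y,y')$, it follows that
\[
\|Qf\|_\Lip\leq C'\|f\theta\|_\Lip\leq C''\|f\|_\Lip.
\]
The operator $Q$ is $w^*$-continuous, and $Q(u\circ q)=u$ on $B$ whenever $u(1)=0$. So the inclusion $\F(B)\to\F(H)$ factors through $\F(K)$.

By dilation, the same holds for every ball centred at $1$, with the same constants. By (F3), the identity of $\F(H)$ factors through $\ell_1(\F(K))\simeq\F(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $H$ is a quotient of a Carnot subgroup $K$ of $G$, then $\F(H)\cemb\F(K)\cemb\F(G)$ by Proposition~\ref{prop:quot} and (F2). Isomorphic Carnot groups are bi-Lipschitz equivalent, so their free spaces are isomorphic. Both converses are contained in Theorem~\ref{thm:B}.
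\end{proof}

\subsection{Examples}\hfill\medskip

\noindent{\it Euclidean spaces and the Heisenberg group.} Let $G$ be a Carnot group with first layer $W$, and let $\Heis$ be the three-dimensional Heisenberg group. By Theorem~\ref{thm:A}, $\F(\R^m)\cemb\F(G)$ if and only if $m\leq\dim W$. Also, $\F(\Heis)\cemb\F(G)$ if and only if $G$ is not abelian. Indeed, two non-commuting vectors of $W$ generate a Carnot subgroup that maps onto $\Heis$, while subquotients of abelian groups are abelian. In view of (F2), $\F(\Heis)$ is not isomorphic to a complemented subspace of $\F(M)$ for any $M\subseteq\R^m$.\medskip

\noindent{\it Groups with layers of equal dimensions.} The group $\Heis\times\R^2$ and the five-dimensional Heisenberg group both have layers of dimensions $4$ and $1$. Their centres have different dimensions, so neither of the two free spaces is complemented in the other.\medskip

\noindent{\it An uncountable family.} The Carnot groups with layers of dimensions $6$ and $3$ correspond to the orbits of $\mathrm{PGL}_6(\R)$ on the subspaces of codimension $3$ in $\bigwedge^2\R^6$. The group has dimension $35$ and the Grassmannian has dimension $36$, so there are uncountably many orbits. We obtain uncountably many Carnot groups, all homeomorphic to $\R^9$ and of Hausdorff dimension $12$, none of whose free spaces is complemented in another.

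\subsection{Applications}\hfill\medskip

A Carnot group can be recovered from the free space over any subset of positive measure, even a totally disconnected one.

\begin{corollary}
Let $E\subseteq G$ and $E'\subseteq H$ be measurable subsets of positive measure in Carnot groups. If $\F(E)\simeq\F(E')$, then $G$ and $H$ are isomorphic.
\end{corollary}
\begin{proof}
Carnot groups are doubling, so (F2) gives $\F(E')\cemb\F(G)$ and $\F(E)\cemb\F(H)$. By Theorem~\ref{thm:B}, each group is a subquotient of the other.
\end{proof}

By a theorem of Berestovskii \cite{Ber}, every compatible left-invariant geodesic metric on a connected Lie group is sub-Finsler. It is therefore bi-Lipschitz equivalent to a Carnot--Carath\'eodory metric.

\begin{corollary}\label{cor:geodesic}
Let $G$ and $H$ be nontrivial connected Lie groups with compatible left-invariant geodesic metrics.
\begin{enumerate}[\upshape(i)]
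\item If $\F(H)\cemb\F(G)$, then the topological and Hausdorff dimensions of $H$ do not exceed those of $G$.
\item If $\F(H)\cemb\F(\R^m)$ for some $m$, then the metric of $H$ is bi-Lipschitz equivalent to a left-invariant Riemannian metric.
\end{enumerate}
\end{corollary}
\begin{proof}
The dimension of each layer can only decrease when we pass to a subquotient. The topological and Hausdorff dimensions of $G$ are $\sum_j\dim W_j$ and $\sum_jj\dim W_j$ (see \cite{Mit}). So (i) follows from Theorem~\ref{thm:B}. In (ii), the group $\wH$ is abelian, which means that the horizontal subspace of $H$ is its whole Lie algebra.
\end{proof}

For instance, $\mathrm{SU}(2)$ has non-isomorphic free spaces for its Riemannian metric and for a Carnot--Carath\'eodory metric of rank two. Both spaces have the metric approximation property by \cite{DK}.

\section{Problems and Notes}\label{section:problems}
Our proof depends on the projection, which is what allows a label to be read off along a curve. We do not know whether it can be dispensed with.

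\begin{question}
Let $G$ and $H$ be Carnot groups such that $\F(H)$ embeds isomorphically into $\F(G)$. Must $H$ be a subquotient of $G$?
\end{question}

The $w^*$-continuity of the operators was used in Proposition~\ref{prop:moves}, in Lemma~\ref{lem:b}, and in the choice of $\varepsilon_k$. Our results therefore make no assertion about arbitrary isomorphisms between the dual spaces. Being infinitesimal, they also say nothing about word metrics.

Finally, we have not addressed the converse of Theorem~\ref{thm:B} outside the class of Carnot groups. The Riemannian case of the following is the question of Doucha and Kaufmann mentioned in the introduction.

\begin{question}
Is $\F(G)\simeq\F(\wG)$ for every sub-Riemannian group $G$?
\end{question}

\end{document}
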